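\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Pre}{Pre}

\title{A proof of the Bollob\'as--Thomason conjecture\\ on judicious partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bollob\'as and Thomason conjectured that the vertices of every $r$-uniform
hypergraph with $m$ edges can be partitioned into $r$ classes, each meeting at
least $rm/(2r-1)$ edges. We prove this for all $r$ and all $m$, with repeated
edges allowed, and determine all extremal hypergraphs. The conjecture was known
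for $r\le 3$, and for $r=4$ when $m$ is large. We also solve the problem
asymptotically for every number $k>r$ of classes: every simple $r$-uniform
hypergraph has a $k$-partition in which each class meets at least
$m/(k-r+1)-o(m)$ edges, and this is best possible. The proofs rest on two
inequalities for random orderings.
\end{abstract}

\section{Introduction}

Hypergraphs are finite and may have repeated edges. A hypergraph without
repeated edges is \emph{simple}. For a hypergraph $H=(V,E)$ and $S\subseteq V$,
let $d(S)$ be the number of edges that meet $S$. Put
\[
 \mu_k(H)=\max_{V=V_1\cup\dots\cup V_k}\ \min_{1\le i\le k} d(V_i),
\]
where the maximum is over all partitions of $V$ into $k$ possibly empty classes.

\begin{conjecture}[Bollob\'as and Thomason; see \cite{BRT,BS}]
Every $r$-uniform hypergraph $H$ with $m$ edges satisfies
$\mu_r(H)\ge \frac{r}{2r-1}\,m$.
\end{conjecture}

The complete $r$-uniform hypergraph on $2r-1$ vertices shows that the constant
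cannot be increased, since some class contains at most one vertex.

\subsection*{Previous results}

For $r=2$ a maximum cut gives the required partition. Haslegrave \cite{H1}
proved the conjecture for simple $3$-uniform hypergraphs. For large simple
$3$-uniform hypergraphs, Ma and Yu \cite{MY} obtained $0.65m-o(m)$, and Spink
and Tiba \cite{ST} obtained the asymptotically optimal $\frac{19}{27}m-o(m)$.
For simple $4$-uniform hypergraphs, Lin and Zeng \cite{LZ1} recently proved the
bound $\frac{37}{64}m-O(m^{8/9})$, which gives the conjecture when $m$ is large.

For general $r$, the following lower bounds on $\mu_r(H)/m$ were known.
\begin{center}
\begin{tabular}{ll}
Bollob\'as, Reed and Thomason \cite{BRT} & $(1-1/\mathrm e)/3\approx0.21$\\
Bollob\'as and Scott \cite{BS} & $0.27$\\
Haslegrave \cite{H2} & $r/(3r-4)$ for $r\ge4$\\
Lin and Zeng \cite{LZ2} & $(11-\sqrt{13})/18\approx0.41$
\end{tabular}
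\end{center}

\subsection*{New results}

We prove the conjecture in full and determine when it is tight.

\begin{theorem}\label{main}
Let $r\ge2$ and let $H$ be an $r$-uniform hypergraph with $m\ge1$ edges. Then
\[
 \mu_r(H)\ge\frac{r}{2r-1}\,m .
\]
Equality holds if and only if $H$, with its isolated vertices deleted, is a
regular hypergraph on $2r-1$ vertices.
\end{theorem}

The inequality is a special case of a result that does not need uniformity.

\begin{theorem}\label{mixed}
Let $k\ge2$ and let $H=(V,E)$ be a hypergraph in which every edge has at least
$k$ vertices. Then
\[
 \mu_k(H)\ge\sum_{e\in E}\frac{|e|}{|e|+k-1}.
\]
\end{theorem}

The proofs of these two theorems apply unchanged to edges with positive real
weights. The case $k=2$ of Theorem~\ref{mixed} is contained in \cite{LZ1}.

For $k>r$ classes one has to exclude repeated edges, because $m$ copies of one
$r$-set give $\mu_k=0$. For simple hypergraphs our method gives the
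asymptotically optimal bound.

\begin{theorem}\label{many}
Let $k>r\ge2$. Every simple $r$-uniform hypergraph $H$ with $m$ edges satisfies
\[
 \mu_k(H)\ge\frac{m}{k-r+1}-4m^{r/(r+1)} .
\]
For every $m$ there is such a hypergraph with $\mu_k(H)\le m/(k-r+1)$.
\end{theorem}

For graphs, the bound $m/(k-1)-o(m)$ is due to Ma, Yen and Yu \cite{MYY}.

The constant in Theorem~\ref{main} tends to $1/2$ as $r\to\infty$. In
Section~\ref{final} we show that this limit cannot be improved even for simple
hypergraphs with arbitrarily many edges. We also show there that the partition
in Theorem~\ref{main} can be found in randomized polynomial time.

\subsection*{The method}

Call a set $S$ \emph{small} if $d(S)\le\mu_r(H)$. There are no $r$ disjoint sets
that all fail to be small. Scan the vertices in random order, and keep each
vertex if the set of kept vertices stays small. We show that the resulting small
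set meets any given edge with probability at least $r/(2r-1)$. Taking
expectations then gives the conjecture.

To bound this probability we use the vertices $v_1,\dots,v_r$ of the edge as
seeds for $r$ classes. Each seed has a \emph{cost}, which measures how hard it
is to extend it to a set that is not small. Lemma~\ref{packing} shows that the
costs sum to at least $1$, since otherwise the seeds would have disjoint
extensions. Lemma~\ref{early} shows that the random scan is then likely to keep
one of the seeds.

\section{A packing lemma}

An \emph{up-set} on a finite set $W$ is a family $\U$ of subsets of $W$ that is
closed under taking supersets. It may be empty, and it may contain $\emptyset$.
Let $n=|W|$, and let $f_j(\U)$ be the proportion of the $j$-element subsets of
$W$ that are \emph{not} in $\U$. Define
\[
 \cost(\U)=\frac1{n+1}\sum_{j=0}^n f_j(\U)\in[0,1].
\]
Suppose that we add a new element $x$ to $W$ and order $W\cup\{x\}$ uniformly at
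random. The number of elements before $x$ is uniform on $\{0,\dots,n\}$, and all
sets of a given size are equally likely to be the set of these elements. Hence
\begin{equation}\label{costprob}
 \cost(\U)=\PP(\text{the set of elements before $x$ is not in }\U).
\end{equation}

\begin{lemma}\label{packing}
Let $\U_1,\dots,\U_k$ be up-sets on $W$ with $\sum_{i=1}^k\cost(\U_i)<1$. Then
there are pairwise disjoint sets $C_1\in\U_1,\dots,C_k\in\U_k$.
\end{lemma}

\begin{proof}
We use induction on $n=|W|$. Write $s=\sum_i\cost(\U_i)$. The empty family has
cost $1$, so each $\U_i$ is nonempty and therefore contains $W$. If every $\U_i$
contains $\emptyset$, take every $C_i=\emptyset$. This covers the case $n=0$. So
we may assume that $n\ge1$ and $\emptyset\notin\U_1$.

We give one element to the first family and withhold it from the others. For
$z\in W$, define up-sets on $W\setminus\{z\}$ by
\[
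 \U_1^z=\{C\subseteq W\setminus\{z\}: C\cup\{z\}\in\U_1\},\qquad
 \U_i^z=\{C\subseteq W\setminus\{z\}: C\in\U_i\}\quad(i\ge2).
\]
Choose $z\in W$ uniformly at random. If $C$ is a uniform $j$-subset of
$W\setminus\{z\}$, then $C$ is a uniform $j$-subset of $W$ and $C\cup\{z\}$ is a
uniform $(j+1)$-subset of $W$. Since $f_0(\U_1)=1$ and $f_n(\U_i)=0$, we get
\begin{align*}
 \EE\cost(\U_1^z)&=\frac1n\sum_{j=1}^{n}f_j(\U_1)
   =\frac{(n+1)\cost(\U_1)-1}{n},\\
 \EE\cost(\U_i^z)&=\frac1n\sum_{j=0}^{n-1}f_j(\U_i)
   =\frac{(n+1)\cost(\U_i)}{n}\qquad(i\ge2).
\end{align*}
So some $z$ satisfies
\begin{equation}\label{step}
 \sum_{i=1}^k\cost(\U_i^z)\le\frac{(n+1)s-1}{n}<s<1 .
\end{equation}
By induction the families $\U_i^z$ have pairwise disjoint members. Add $z$ to
the first of these members.
\end{proof}

Families with no choice of pairwise disjoint members are called
\emph{cross-dependent}; see for instance \cite{FK}. Thus the lemma says that
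cross-dependent up-sets have total cost at least $1$.

\section{Early markers in a random ordering}

Let $\U_1,\dots,\U_r$ be up-sets on $W$, where $r\ge2$, and put
$a_i=\cost(\U_i)$. Let $v_1,\dots,v_r$ be distinct elements outside $W$, which
we call \emph{markers}. Order $W\cup\{v_1,\dots,v_r\}$ uniformly at random. For
a marker $x$, let $\Pre(x)$ be the set of elements \emph{of $W$} that precede
$x$. Call $v_i$ \emph{early} if $\Pre(v_i)\notin\U_i$. By \eqref{costprob},
\[
 \PP(v_i\text{ is early})=a_i .
\]

\begin{lemma}\label{early}
We have
\[
 \PP(\text{no marker is early})\le\frac{1-a_r}{1+a_1+\dots+a_{r-1}} .
\]
\end{lemma}

\begin{proof}
Let $\U$ be any up-set on $W$, let $x$ be a marker, and let $\sigma$ be a
possible initial segment of the ordering that does not contain $x$. Let $P$ be
the set of elements of $W$ in $\sigma$. Given that the ordering starts with
$\sigma$, the relative order of $(W\setminus P)\cup\{x\}$ is still uniform. So
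$\Pre(x)$ is then distributed as $P\cup Y$, where $Y$ has the unconditional
distribution of $\Pre(x)$. Since $\U$ is an up-set,
\begin{equation}\label{nbu}
 \PP(\Pre(x)\notin\U\mid\sigma)=\PP(P\cup Y\notin\U)
 \le\PP(Y\notin\U)=\cost(\U).
\end{equation}
(This is a form of the ``new better than used'' property of monotone systems in
reliability theory; see \cite{BP}.)

Let $F_j$ be the event that $v_j$ is early and no early marker precedes it. The
events $F_1,\dots,F_r$ partition the event that some marker is early. Put
\[
 h_j=\PP(F_j),\qquad h=h_1+\dots+h_{r-1}.
\]
Whether $F_j$ occurs is determined by the initial segment that ends with $v_j$.
Call such a segment a \emph{$j$-segment} if it makes $F_j$ occur.

Let $i\ne j$ and let $\sigma$ be a $j$-segment. If $v_i$ lies in $\sigma$, then
$v_i$ is not early. Otherwise \eqref{nbu} applies. In both cases
$\PP(v_i\text{ is early}\mid\sigma)\le a_i$, and so
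\begin{equation}\label{one}
 \PP(F_j\text{ and }v_i\text{ is early})\le h_ja_i\qquad(i\ne j).
\end{equation}

We claim that also
\begin{equation}\label{two}
 \PP(F_r\text{ and }v_i\text{ is early})\le h_ia_i\qquad(i<r).
\end{equation}
Take an ordering in which $F_r$ occurs and $v_i$ is early. Then $v_r$ precedes
$v_i$. Exchange the positions of these two markers. This can only shrink
$\Pre(v_i)$, so $v_i$ is still early. The elements before its new position are
unchanged, and none of them is an early marker. So the new ordering lies in the
event
\[
 F_i\cap\{v_r\text{ comes after }v_i\}\cap\{\Pre(v_r)\notin\U_i\}.
\]
Applying \eqref{nbu}, with $x=v_r$ and $\U=\U_i$, to each $i$-segment not
containing $v_r$ shows that this event has probability at most $h_ia_i$. The
exchange is injective, so \eqref{two} follows.

Now $a_i=\sum_{j=1}^r\PP(F_j\text{ and }v_i\text{ is early})$, and the term
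$j=i$ equals $h_i$. For $i=r$, \eqref{one} gives $a_r\le h_r+ha_r$. For $i<r$,
\eqref{one} and \eqref{two} give
\[
 a_i\le h_i+(h-h_i)a_i+h_ia_i=h_i+ha_i .
\]
Thus $h_i\ge(1-h)a_i$ for every $i$. Summing over $i<r$ gives
$h\ge(1-h)(a_1+\dots+a_{r-1})$, that is, $1-h\le1/(1+a_1+\dots+a_{r-1})$.
Therefore
\begin{equation}\label{last}
 \PP(\text{no marker is early})=1-h-h_r\le(1-h)(1-a_r)
 \le\frac{1-a_r}{1+a_1+\dots+a_{r-1}},
\end{equation}
as required.
\end{proof}

\section{Proof of the conjecture}\label{proof}

A \emph{complex} on $V$ is a family $\K$ of subsets of $V$ that contains
$\emptyset$ and is closed under taking subsets. Its \emph{random greedy set} $B$
is formed as follows. Start with $B=\emptyset$, scan $V$ in a uniformly random
order, and add each vertex $v$ to $B$ if $B\cup\{v\}\in\K$. The final set $B$
always belongs to $\K$.

Given a set $e=\{v_1,\dots,v_r\}\subseteq V$ with $r\ge2$, put
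\begin{equation}\label{links}
 W=V\setminus e,\qquad
 \U_i=\{C\subseteq W: C\cup\{v_i\}\notin\K\},\qquad a_i=\cost(\U_i).
\end{equation}
Each $\U_i$ is an up-set on $W$. Regard $v_1,\dots,v_r$ as markers in the
ordering that defines $B$.

Suppose that $B\cap e=\emptyset$. Let $C$ be the set that has been built when
$v_i$ is scanned. Then $C\subseteq\Pre(v_i)$, because $C$ contains no marker.
Also $C\in\U_i$, because $v_i$ is rejected. So $\Pre(v_i)\in\U_i$ for every $i$,
and no marker is early. Lemma~\ref{early} now gives, for any labelling of $e$,
\begin{equation}\label{key}
 \PP(B\cap e=\emptyset)\le\PP(\text{no marker is early})
 \le\frac{1-a_r}{1+a_1+\dots+a_{r-1}} .
\end{equation}

\begin{theorem}\label{complex}
Let $k\ge2$, and let $\K$ be a complex on $V$ such that, among any $k$ pairwise
disjoint subsets of $V$, at least one belongs to $\K$. Let $B$ be its random
greedy set. Then every set $e\subseteq V$ of size $r\ge k$ satisfies
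\[
 \PP(B\cap e\ne\emptyset)\ge\frac{r}{r+k-1}.
\]
\end{theorem}

\begin{proof}
Use the notation \eqref{links}. If $k$ of the families $\U_i$ had pairwise
disjoint members $C_i$, then the sets $C_i\cup\{v_i\}$ would be $k$ pairwise
disjoint sets outside $\K$. So, by Lemma~\ref{packing}, any $k$ of the numbers
$a_1,\dots,a_r$ have sum at least $1$.

Label $e$ so that $a_r$ is the largest of these numbers, and put
$s=a_1+\dots+a_r$. Then $a_r\ge1/k$, and averaging over all choices of $k$
indices gives $s\ge r/k$. By \eqref{key},
\begin{equation}\label{chain}
 \PP(B\cap e=\emptyset)\le\frac{1-a_r}{(1-a_r)+s}
 \le\frac{1-1/k}{(1-1/k)+r/k}=\frac{k-1}{r+k-1}.
\end{equation}
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mixed} and of the inequality in
Theorem~\ref{main}]
Let
\[
 \K=\{S\subseteq V: d(S)\le\mu_k(H)\}.
\]
This is a complex. Any $k$ pairwise disjoint sets outside $\K$ could be extended
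to a partition in which every class meets more than $\mu_k(H)$ edges, which is
impossible. So Theorem~\ref{complex} applies. Since $B$ always lies in $\K$,
\begin{equation}\label{average}
 \mu_k(H)\ge\EE\, d(B)=\sum_{e\in E}\PP(B\cap e\ne\emptyset)
 \ge\sum_{e\in E}\frac{|e|}{|e|+k-1}.
\end{equation}
When $H$ is $r$-uniform and $k=r$, the right side is $rm/(2r-1)$.
\end{proof}

\section{More than $r$ classes}

\begin{proof}[Proof of Theorem~\ref{many}]
We may assume $m\ge1$. Put $\ell=k-r+1\ge2$, $\mu=\mu_k(H)$ and
$D=3m^{r/(r+1)}$. Let $B$ be the random greedy set of the complex
\[
 \K=\{S\subseteq V:d(S)\le\mu+D\}.
\]
Let $e$ be an edge that contains a vertex of degree at most $D$. Label that
vertex $v_r$, use the notation \eqref{links}, and put $A=a_1+\dots+a_{r-1}$.

If $C\in\U_i$, then $d(C\cup\{v_i\})>\mu$. If $C\in\U_r$, then even
\[
 d(C)\ge d(C\cup\{v_r\})-D>\mu .
\]
Consider the list of $k$ up-sets consisting of $\U_1,\dots,\U_{r-1}$ and $\ell$
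copies of $\U_r$. Suppose they had pairwise disjoint members. Adding $v_i$ to
the $i$th member for each $i<r$ would give $k$ pairwise disjoint sets, each
meeting more than $\mu$ edges. This is impossible, so Lemma~\ref{packing} gives
$A+\ell a_r\ge1$. As $\ell\ge2$, it follows that
\[
 1-a_r\le\frac{\ell-1+A}{\ell}\le\frac{\ell-1}{\ell}\,(1+A).
\]
By \eqref{key}, $B$ meets $e$ with probability at least $1/\ell$.

At most $rm/D$ vertices have degree greater than $D$. Since $H$ is simple and
$r^r/r!\le3^r$, the number of edges consisting only of such vertices is at most
\[
 \frac{(rm/D)^r}{r!}\le\Bigl(\frac{3m}{D}\Bigr)^r=m^{r/(r+1)}.
\]
Hence $\mu+D\ge\EE\, d(B)\ge(m-m^{r/(r+1)})/\ell$, which gives the lower bound.

For the upper bound, take $m$ edges that share a common set of $r-1$ vertices
and are otherwise disjoint. In any $k$-partition at least $\ell$ classes avoid
the common set, and one of them meets at most $m/\ell$ edges.
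\end{proof}

\section{The extremal hypergraphs}

We now prove the statement about equality in Theorem~\ref{main}.

Suppose that $H$ has exactly $2r-1$ non-isolated vertices, all of the same
degree. That degree is $rm/(2r-1)$. In any $r$-partition some class contains at
most one of these vertices, so equality holds.

Conversely, suppose that $\mu:=\mu_r(H)=rm/(2r-1)$, and let
$\K=\{S:d(S)\le\mu\}$.

\medskip\noindent\textbf{Claim.}
\emph{For every edge $e=\{v_1,\dots,v_r\}$ there is a set
$Z_e\subseteq V\setminus e$ of size $r-1$ such that, in the notation
\eqref{links}, $\U_i=\{C\subseteq W:C\cap Z_e\ne\emptyset\}$ for every $i$.}

\begin{proof}
Equality in \eqref{average} forces equality throughout \eqref{chain} for every
edge, with $k=r$. Thus $s=1$ and $\max_ia_i=1/r$, so every $a_i$ equals $1/r$.
In particular $\emptyset\notin\U_i$ for every $i$.

It also follows that equality holds in \eqref{key}, and hence in \eqref{last},
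for \emph{every} labelling of $e$. Equality in \eqref{last} requires
$h_r=(1-h)a_r$, and therefore equality in \eqref{one} for $i=r$ and all $j<r$.
Since the labelling is arbitrary, we conclude that
\[
 \PP(v_i\text{ is early}\mid\sigma)=a_i
 \quad\text{for all $i\ne j$ and all $j$-segments $\sigma$.}
\]

Let $P\subseteq W$ with $P\notin\U_j$. Any ordering of $P$ followed by $v_j$ is
a $j$-segment. So equality holds in \eqref{nbu} for this segment, with $x=v_i$
and $\U=\U_i$. The random set $Y$ in \eqref{nbu} equals each subset of $W$ with
positive probability. Hence, for all $P,Y\subseteq W$ and $i\ne j$,
\[
 P\notin\U_j\ \text{ and }\ Y\notin\U_i\quad\Longrightarrow\quad
 P\cup Y\notin\U_i .
\]
Taking $Y=\emptyset$ shows that all the $\U_i$ are equal. The implication then
says that the sets outside this common family are closed under unions. They are
therefore exactly the subsets of a single set, which we write as
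$W\setminus Z_e$. By \eqref{costprob}, $a_i=1/(|Z_e|+1)$, so $|Z_e|=r-1$.
\end{proof}

By the claim, $\emptyset\notin\U_i$, so every vertex of $H$ has degree at most
$\mu$. Let $\Gamma$ be the graph on $V$ whose edges are the pairs $\{x,y\}$ with
$d(\{x,y\})>\mu$. It has the following properties.
\begin{enumerate}
\item[(a)] $\Gamma$ has no matching of size $r$, by the definition of $\mu$.
\item[(b)] If $e\in E$ and $v\in e$, then the $\Gamma$-neighbours of $v$ outside
$e$ are exactly the vertices of $Z_e$. This follows from the claim.
\item[(c)] A vertex is isolated in $\Gamma$ if and only if it is isolated in
$H$. One direction follows from (b), since $Z_e\ne\emptyset$. The other holds
because all degrees in $H$ are at most $\mu$.
\end{enumerate}

Fix $e\in E$ and write $Z=Z_e$. Suppose that some vertex $y\notin e\cup Z$ is
not isolated.

No edge of $\Gamma$ is disjoint from $e\cup Z$, since together with a matching
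of $Z$ into $e$ it would contradict (a). By (b), every edge of $\Gamma$ with an
end outside $e\cup Z$ therefore has its other end in $Z$. In particular $y$ has
a neighbour $z\in Z$.

If $\Gamma$ had an edge $vv'$ inside $e$, then $yz$, $vv'$ and a perfect
matching between $Z\setminus\{z\}$ and $e\setminus\{v,v'\}$ would contradict
(a). So $Z$ meets every edge of $\Gamma$.

By (c), $z$ lies in some edge $e'\in E$. By (b), $\Gamma$ contains the complete
bipartite graph between $e'$ and $Z_{e'}$, so $Z$ contains one of its two sides.
Since $|Z|=r-1$, we have $Z=Z_{e'}$. This contradicts $z\in e'\cap Z$.

So all non-isolated vertices lie in $e\cup Z$. These $2r-1$ vertices have
degrees at most $rm/(2r-1)$, and their degrees sum to $rm$. Hence they all have
the same degree. This completes the proof of Theorem~\ref{main}.\qed

\section{Two complements}\label{final}

\subsection*{Large simple hypergraphs}

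A class of a uniformly random $r$-partition meets $(1-(1-1/r)^r)m$ edges on
average, which is more than $(1-1/\mathrm e)m>0.63m$. A conjecture of Bollob\'as
and Scott, as stated in \cite{ST}, predicts that for simple hypergraphs all
classes can attain this average up to $o(m)$. Spink and Tiba \cite{ST} proved
this for $r=3$. It fails for large $r$.

\begin{proposition}\label{upper}
Let $r\ge2$ and $1\le j\le r/2+1$ be integers. There are simple $r$-uniform
hypergraphs $H$ with an arbitrarily large number $m$ of edges and
\[
 \mu_r(H)\le\Bigl(\frac{r-1}{2r-2j+1}+\frac1j\Bigr)m .
\]
\end{proposition}

\begin{proof}
Let $X$ be a set of $2r-2j+1\ge r-1$ vertices, and let $t\ge1$. For each
$(r-1)$-subset of $X$, form $t$ edges, each consisting of that subset and one
new vertex of its own. There are $m$ new vertices, each of degree $1$. Each
vertex of $X$ has degree $(r-1)m/|X|$.

Since $|X|<2(r-j+1)$, at least $j$ classes of any $r$-partition contain at most
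one vertex of $X$. One of these classes contains at most $m/j$ new vertices.
\end{proof}

For $r=200$ and $j=20$ the coefficient is less than $0.61$. For
$j=\lceil\sqrt r\,\rceil$ it is $\frac12+O(r^{-1/2})$. Let $\gamma_r$ be the
largest constant such that $\mu_r(H)\ge\gamma_rm-o(m)$ for all simple
$r$-uniform $H$. Theorem~\ref{main} and Proposition~\ref{upper} give
\[
 \frac r{2r-1}\le\gamma_r\le\frac12+O(r^{-1/2}),
 \qquad\text{and so}\qquad\lim_{r\to\infty}\gamma_r=\frac12 .
\]
We do not determine $\gamma_r$ for any individual $r\ge4$.

\subsection*{Finding the partition}

The proof gives a randomized polynomial-time algorithm for Theorem~\ref{main}.
Let $n=|V|$ and $\K=\{S:d(S)<rm/(2r-1)\}$. Every $S\in\K$ has
$d(S)\le(rm-1)/(2r-1)$. So some edge $e$ meets the random greedy set with
probability at most $\frac r{2r-1}\bigl(1-\frac1{rm}\bigr)$.

Let $s$ be the total cost of the up-sets \eqref{links} for this edge. Applying
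\eqref{key} with $a_r\ge s/r$ shows that the same probability is at least
\[
 \frac{rs}{r+(r-1)s}\ge\frac{r}{2r-1}\min\{s,1\}.
\]
Hence $s\le1-1/(rm)$.

By \eqref{costprob}, each cost arising in the proof of Lemma~\ref{packing} is
the probability of an event that can be tested in polynomial time. So, with high
probability, polynomially many samples estimate every total cost we need to
within $1/(4rmn)$. Choose the edge of smallest estimated total cost. Then follow
the proof of Lemma~\ref{packing}, always choosing the element $z$ of smallest
estimated total cost. There are at most $n$ choices, and each loses at most
$1/(2rmn)$ against the best one. By \eqref{step} the total cost stays below $1$.
The process therefore ends with $r$ disjoint sets outside $\K$, and the
remaining vertices can be assigned arbitrarily.

\end{document}
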